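# Kähler hyperbolic manifolds have Stein universal covers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a complete Kähler manifold of bounded geometry whose Kähler form has a bounded primitive is Stein and hyperconvex. This proves the Shafarevich conjecture for all Kähler hyperbolic manifolds in the sense of Gromov, with no linearity assumption on the fundamental group. In particular, it applies to every compact Kähler manifold with word-hyperbolic fundamental group and $\pi_2=0$. A relative version treats relatively hyperbolic groups and removes the arithmeticity hypothesis from Sarem's theorem on toroidal compactifications of ball quotients.

## 1. Introduction

A compact complex manifold $X$ is *Kähler hyperbolic* if it has a Kähler form whose lift to the universal cover $\widetilde X$ is the differential of a bounded 1-form [Gr]. Then $\widetilde X$ has no compact subvariety of positive dimension. The Shafarevich conjecture, that universal covers are holomorphically convex, therefore predicts that $\widetilde X$ is Stein.

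### Previous results

The main known positive results use a linear representation, a curvature condition, or an Albanese map.

* The conjecture holds when $\pi_1(X)$ is linear, by Eyssidieux–Katzarkov–Pantev–Ramachandran [EKPR] and Campana–Claudon–Eyssidieux [CCE].
* By Wu [Wu], $\widetilde X$ is Stein if $X$ has a *Kähler* metric of nonpositive sectional curvature.
* Toroidal compactifications of sufficiently deep *arithmetic* ball quotients have Stein universal cover. This is due to Eyssidieux [Ey] in dimension two and to Sarem [Sa] in all dimensions.

Two recent preprints [OA1, OA2] give counterexamples to the general conjecture, the second with large fundamental group. So the question is which geometric hypotheses imply it.

Kähler hyperbolic manifolds are projective [Gr] and have ample canonical bundle [ChY]. Napier's theorem [Na] makes their universal covers convex with respect to sections of high powers of an ample bundle. These results concern sections of line bundles, and Steinness has remained a prediction; see the discussions in [Kh] and [DDJ, §3]. To my knowledge, it was not known in general that $\widetilde X$ has a nonconstant holomorphic function.

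### New results

We write $dd^c=i\partial\bar\partial$, so that $dh\wedge d^ch=i\partial h\wedge\bar\partial h$, and abbreviate plurisubharmonic to psh. Bounded geometry is defined in §2. Every covering of a compact Kähler manifold has it.

**Theorem A.** *Let $(M,\omega)$ be a connected complete Kähler manifold of bounded geometry, and let $o\in M$. The following are equivalent.*

1. *There is a bounded smooth real 1-form $\alpha$ with $(d\alpha)^{1,1}\ge\omega$.*
2. *There are $\varphi\in C^\infty(M)$ and $C>0$ with*
$$\omega\le dd^c\varphi\le C\omega,\qquad |d\varphi|\le C,\qquad \varphi\ge C^{-1}d(o,\cdot)-C.$$

*If they hold, $M$ is Stein and hyperconvex: it has a smooth proper strictly psh function $M\to[-1,0)$.*

**Corollary B.** *The universal cover of a compact Kähler manifold $X$ is Stein and hyperconvex in each of the following cases.*

1. *$X$ is Kähler hyperbolic.*
2. *$\pi_1(X)$ is word-hyperbolic and some Kähler class vanishes on $\pi_2(X)$. This includes every $X$ homotopy equivalent to a closed Riemannian manifold of negative sectional curvature.*
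3. *$X$ is a sufficiently small deformation of a Kähler hyperbolic manifold.*

The form may also degenerate. For a closed semipositive $(1,1)$-form $\theta$ on $X$, let $\operatorname{Null}(\theta)$ be the union of the positive-dimensional irreducible subvarieties $Y$ with $\int_Y\theta^{\dim Y}=0$.

**Theorem C.** *Let $\pi:M\to X$ be a connected covering of a compact Kähler $n$-fold. Let $\theta$ be a smooth closed semipositive $(1,1)$-form on $X$ with $\int_X\theta^n>0$. Assume that $\pi^*\theta=d\alpha$ for a smooth real 1-form satisfying $i\alpha^{1,0}\wedge\alpha^{0,1}\le A\,\pi^*\theta$, with $A$ constant.*

*Then $M$ is Stein if and only if $\operatorname{Null}(\theta)$ has an open neighbourhood $V$ such that $\pi^{-1}(V)$ carries a smooth strictly psh function whose sublevel sets are relatively compact in $M$.*

In §7 we deduce a criterion for relatively hyperbolic fundamental groups (Theorem 7.1), and from it the following.

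**Corollary D.** *Let $\Gamma_0<\mathrm{PU}(n,1)$, $n\ge2$, be any non-uniform lattice, arithmetic or not. It has a finite-index subgroup $\Gamma'$ such that, for every finite-index subgroup $\Gamma<\Gamma'$, the toroidal compactification $X_\Gamma$ of $\mathbb H^n_{\mathbb C}/\Gamma$ has Stein universal cover.*

We do not settle the broader question in [DDJ], where the primitive may be unbounded.

### Method

For Theorem C we follow the scheme of Sarem [Sa, §6], which builds on Napier [Na]. One first constructs a global psh function that may degenerate on a thin set. One then repairs it by convex reparametrisation and gluing. Sarem obtains the first function from the Albanese map, and this is where arithmeticity enters.

We obtain it instead from Theorem 2.1, which also gives Theorem A. To prove Theorem 2.1 we solve Monge–Ampère equations. The result is a negative, possibly singular, psh function with
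$$dd^cu\ge c\,(-u)\,\theta .$$
The factor $-u$ lets the reparametrised function $-\log(-u)$ keep a fixed amount of positivity. That function has such weak singularities that it can be smoothed uniformly on $M$ with arbitrarily small loss.

Placing a test form in a Monge–Ampère equation and then using Cauchy–Schwarz and Hahn–Banach is an idea of Chiose [Ch] and Popovici [Po] on compact manifolds. The iteration in Lemma 3.2 is modelled on Błocki's estimates [Bł]. The smoothing uses ideas of Demailly [De] and Błocki–Kołodziej [BK].

## 2. The setting

Let $(M,\omega)$ be a connected complete Kähler manifold of dimension $n\ge1$. It has *bounded geometry* if every point is the centre of a holomorphic chart onto the ball of radius $4$ in $\mathbb C^n$ in which $\omega$ is equivalent to the Euclidean metric and its coefficients have bounded derivatives of every order. The bounds must be independent of the point.

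Take such charts $z_i$ centred at the points $x_i$ of a sufficiently fine maximal separated set, and put $U_i(s)=\{|z_i|<s\}$. The sets $U_i(1)$ cover $M$, and the cover by the $U_i(4)$ has bounded multiplicity. The transition maps have uniformly bounded derivatives on $U_i(3)\cap U_j(3)$.

Fix a smooth function $0\le\zeta\le1$ on $\mathbb C^n$, equal to $1$ on the unit ball and supported in the ball of radius $2$. Put $\zeta_i=\zeta\circ z_i$. The function
$$\rho=\frac{\sum_i\zeta_i\,d(o,x_i)}{\sum_i\zeta_i}$$
is smooth and satisfies
$$|\rho-d(o,\cdot)|+|d\rho|+|dd^c\rho|\le C.\tag{2.1}$$

In §§2–5, $M$ has bounded geometry and $\theta$ is a smooth closed semipositive $(1,1)$-form with $\theta$ and $\nabla\theta$ bounded. We assume:

* **(H1)** There are a smooth $(1,0)$-form $a$ and a constant $A>0$ such that $\alpha=a+\bar a$ satisfies $(d\alpha)^{1,1}\ge\theta$ and $ia\wedge\bar a\le A\theta$.
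* **(H2)** There are $R,v_0>0$ such that $\int_{B(x,R)}\theta^n\ge v_0$ for every $x\in M$.

All our results follow from the next statement.

**Theorem 2.1.** *For every $\eta>0$ there are $\varphi\in C^\infty(M)$ and $C>0$ with*
$$dd^c\varphi\ge\theta-\eta\omega,\qquad |d\varphi|+|dd^c\varphi|\le C,\qquad \varphi\ge C^{-1}d(o,\cdot)-C.$$

Hypothesis (H1) is used only through the following inequality. Put $P=16A$.

**Lemma 2.2.** *For every smooth closed semipositive $(n-1,n-1)$-form $\Theta$ and every compactly supported real Lipschitz function $h$,*
$$\int h^2\,\theta\wedge\Theta\le P\int dh\wedge d^ch\wedge\Theta .$$

*Proof.* Call the two integrals $I$ and $D$. By Stokes' theorem,
$$I\le\int h^2\,d\alpha\wedge\Theta=-2\int h\,dh\wedge\alpha\wedge\Theta=-4\operatorname{Re}\int h\,\partial h\wedge\bar a\wedge\Theta .$$
Apply Cauchy–Schwarz to the semipositive Hermitian form $(\beta,\gamma)\mapsto\int i\beta\wedge\bar\gamma\wedge\Theta$ on $(1,0)$-forms. This gives $I\le4D^{1/2}(AI)^{1/2}$. ∎

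In particular $M$ is noncompact: otherwise $h=1$ and $\Theta=\theta^{n-1}$ would contradict (H2).

## 3. A Monge–Ampère estimate

We use the following theorem of Cheng and Yau [CY, Theorem 4.4].

> On a complete Kähler manifold of bounded geometry, for $K>0$ and $F\in C_c^\infty(M)$, the equation $(\omega+dd^cv)^n=e^{Kv+F}\omega^n$ has a bounded smooth solution such that $\omega+dd^cv$ is a Kähler metric uniformly equivalent to $\omega$.

Fix $\varepsilon,\delta\in(0,1]$ and write $\omega_u=\varepsilon\omega+dd^cu$.

**Lemma 3.1.** *For every $g\in C_c^\infty(M)$ with $g\ge0$, there is a unique smooth function $u=u_g$ tending to $0$ at infinity such that*
$$\omega_u>0,\qquad \omega_u^n=e^{\delta u}(\varepsilon^n+g)\,\omega^n.\tag{3.1}$$
*It satisfies $u\le0$, and $u<0$ wherever $g>0$. For two such functions $g,g'$,*
$$u_g-u_{g'}\le\frac1\delta\,\sup_M\log^+\frac{\varepsilon^n+g'}{\varepsilon^n+g}.\tag{3.2}$$

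*Proof.* Apply the Cheng–Yau theorem with $K=\delta\varepsilon$ and $F=\log(1+g/\varepsilon^n)$, and set $u=\varepsilon v$. The operator
$$Lw=\int_0^1\operatorname{tr}_{\omega+t\,dd^cv}(dd^cw)\,dt$$
is uniformly elliptic with bounded coefficients, and $Lv=Kv+F$. By (2.1), $Le^{\pm\kappa\rho}\le Ke^{\pm\kappa\rho}$ for some $\kappa>0$. Choose $C$ with $|v|\le Ce^{-\kappa\rho}$ on $\operatorname{supp}F$.

For $s>0$, each of the two functions
$$w=\pm v-Ce^{-\kappa\rho}-se^{\kappa\rho}$$
tends to $-\infty$ at infinity, is negative on $\operatorname{supp}F$, and satisfies $Lw\ge Kw$ elsewhere. So it has no positive maximum. Letting $s\to0$ gives $|v|\le Ce^{-\kappa\rho}$, and $u$ tends to $0$.

At a positive maximum of $u_g-u_{g'}$ we have $\omega_{u_g}\le\omega_{u_{g'}}$. Comparing the two equations there proves (3.2). This gives uniqueness, and taking $g'=0$ gives $u\le0$. Finally, if $u(x)=0$, then $x$ is a maximum point. Hence $\omega_u^n\le\varepsilon^n\omega^n$ at $x$, and $g(x)=0$. ∎

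The constants in the next lemma do not depend on $\varepsilon$, $\delta$ or $g$.

**Lemma 3.2.** *Let $u=u_g$ and $E=\int(-u)\,g\,\omega^n$. Then*
$$\int u^2\,\theta\wedge\omega_u^{n-1}\le PE,\qquad \int(-u)^{n+1}\theta^n\le n!\,P^nE.$$

*Proof.* For $s>0$ let $h=\max(-u-s,0)$. This function is Lipschitz and has compact support. Put
$$I_k=\int h^{k+1}\,\theta^k\wedge\omega_u^{n-k}\quad(1\le k\le n),\qquad S=\sum_{j=0}^{n-1}\omega_u^j\wedge(\varepsilon\omega)^{n-1-j}.$$
The form $S$ is closed and $S\ge\omega_u^{n-1}$. Since $u\le0$,
$$dd^cu\wedge S=\omega_u^n-\varepsilon^n\omega^n\le g\,\omega^n.$$
Lemma 2.2 and integration by parts give
$$I_1\le P\int dh\wedge d^ch\wedge S=P\int h\,dd^cu\wedge S\le PE.$$

For $1\le k<n$, apply Lemma 2.2 to $h^{(k+2)/2}$ and $\Theta=\theta^k\wedge\omega_u^{n-k-1}$:
$$I_{k+1}\le P\frac{(k+2)^2}{4}\int h^k\,dh\wedge d^ch\wedge\Theta=P\frac{(k+2)^2}{4(k+1)}\int h^{k+1}dd^cu\wedge\Theta\le(k+1)P\,I_k.$$
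The last step uses $dd^cu\le\omega_u$. Thus $I_n\le n!\,P^nE$. Let $s\downarrow0$ and use monotone convergence. ∎

## 4. A singular plurisubharmonic function

Put $c=1/(2nP)$ and $B_0=2\,n!\,P^n$.

**Proposition 4.1.** *There is a psh function $u:M\to[-\infty,0)$ such that $\int(-u)^{n+1}\theta^n\le B_0$ and*
$$dd^cu\ge c\,(-u)\,\theta$$
*in the sense of currents.*

For orientation, take the unit ball with $\theta=-dd^c\log(1-|z|^2)$. The functions $-(1-|z|^2)^b$ with $\frac n{n+1}<b<1$ satisfy inequalities of this form.

*Proof.* **Step 1: a compact convex set.** Choose a nonzero smooth function $f\ge0$ with compact support in the open set $\{\theta^n>0\}$. By Hölder's inequality, after multiplying $f$ by a small constant we have
$$\int w f^n\omega^n\le\Big(B_0^{-1}\int w^{n+1}\theta^n\Big)^{1/(n+1)}\tag{4.1}$$
for all measurable $w\ge0$.

For $\varepsilon\in(0,1]$, let $\mathcal K_\varepsilon\subset L^1_{\rm loc}(M)$ be the set of $\varepsilon\omega$-psh functions $u\le0$ with $\int(-u)^{n+1}\theta^n\le B_0$. It is convex, and it is closed by Fatou's lemma.

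On a connected manifold, a sequence of nonpositive $\omega$-psh functions either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\rm loc}$. This is [Hö, Theorem 3.2.12], applied after adding local potentials of $\omega$. The integral bound excludes the first alternative. So $\mathcal K_\varepsilon$ is compact, and so is its closed convex subset
$$\mathcal C_\varepsilon=\Big\{u\in\mathcal K_\varepsilon:\ \int f\,\omega_u\wedge\omega^{n-1}\ge\int f^2\omega^n\Big\}.$$

Let $\mathcal T$ be the convex cone of smooth compactly supported semipositive $(n-1,n-1)$-forms. For $T\in\mathcal T$ set
$$\ell_T(u)=\int T\wedge\omega_u-c\int(-u)\,T\wedge\theta .$$
This is linear in $T$, and affine and continuous in $u\in L^1_{\rm loc}$.

**Step 2: for each $T\in\mathcal T$ there is $u\in\mathcal C_\varepsilon$ with $\ell_T(u)\ge0$.** Write $T\wedge\theta=m\,\omega^n$, and suppose first that $m\not\equiv0$. Fix $\delta\in(0,1]$. For $\lambda\ge0$, let $u^\lambda$ solve (3.1) with
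$$g=f^n+\lambda m.$$

By (3.2), the function $\lambda\mapsto\lambda\int(-u^\lambda)\,m\,\omega^n$ is continuous. It vanishes at $0$. It tends to infinity, because $u^\lambda\le u^1$ for $\lambda\ge1$ and $u^1<0$ where $m>0$. We may therefore choose $\lambda>0$ so that $u=u^\lambda$ satisfies
$$\lambda\int(-u)\,m\,\omega^n=1.\tag{4.2}$$

By (4.1) and Lemma 3.2,
$$E=1+\int(-u)f^n\omega^n\le1+(E/2)^{1/(n+1)}.$$
This forces $E\le2$. Hence
$$u\in\mathcal K_\varepsilon,\qquad \int u^2\,\theta\wedge\omega_u^{n-1}\le2P.\tag{4.3}$$

Write $T\wedge\omega_u=p\,\omega^n$ and $\theta\wedge\omega_u^{n-1}=q\,\omega^n$. Since $\theta\ge0$,
$$\theta\le(\operatorname{tr}_{\omega_u}\theta)\,\omega_u=n\,\frac{\theta\wedge\omega_u^{n-1}}{\omega_u^n}\,\omega_u .$$
Wedge this with $T$ and use $\omega_u^n\ge\lambda e^{\delta u}m\,\omega^n$. We obtain the pointwise inequality
$$\lambda e^{\delta u}m^2\le n\,p\,q.$$
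Take square roots, multiply by $-u$, and integrate. Cauchy–Schwarz and (4.3) give
$$\lambda\Big(\int(-u)e^{\delta u/2}m\,\omega^n\Big)^2\le n\int p\,\omega^n\int u^2q\,\omega^n\le2nP\int T\wedge\omega_u .$$
By (4.2), this says
$$c\Big(\int(-u)e^{\delta u/2}m\,\omega^n\Big)^2\le\Big(\int(-u)\,m\,\omega^n\Big)\int T\wedge\omega_u.\tag{4.4}$$

We also have $\omega_u^n\ge e^{\delta u}f^n\omega^n$. The arithmetic–geometric mean inequality then gives
$$\int f\,\omega_u\wedge\omega^{n-1}\ge\int e^{\delta u/n}f^2\omega^n.\tag{4.5}$$

Denote the function just constructed by $u_\delta$. Along some sequence $\delta\to0$, it converges in $L^1_{\rm loc}$ and almost everywhere to some $u\in\mathcal K_\varepsilon$. Then $\delta u_\delta\to0$ almost everywhere. Fatou's lemma in (4.5) shows that $u\in\mathcal C_\varepsilon$. Fatou's lemma in (4.4) shows that $J=\int(-u)\,m\,\omega^n$ satisfies
$$cJ^2\le J\int T\wedge\omega_u .$$
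Since $\int T\wedge\omega_u\ge0$, we get $\ell_T(u)\ge0$ whether or not $J$ vanishes.

In particular $\mathcal C_\varepsilon$ is nonempty. If $m\equiv0$, any of its elements satisfies $\ell_T\ge0$.

**Step 3: one function for all $T$.** Let $T_1,\dots,T_k\in\mathcal T$. The image of $\mathcal C_\varepsilon$ under $(\ell_{T_1},\dots,\ell_{T_k})$ is a compact convex subset of $\mathbb R^k$. Suppose it missed $[0,\infty)^k$. Strict separation would give $t_1,\dots,t_k\ge0$ with $\sum t_j\ell_{T_j}<0$ on $\mathcal C_\varepsilon$. This contradicts Step 2 for $T=\sum t_jT_j$.

So the closed subsets $\{\ell_T\ge0\}$ of $\mathcal C_\varepsilon$ have the finite intersection property. By compactness they have a common point $u_\varepsilon$, and
$$\varepsilon\omega+dd^cu_\varepsilon\ge c\,(-u_\varepsilon)\,\theta .$$

**Step 4: $\varepsilon\to0$.** All the $u_\varepsilon$ lie in the compact set $\mathcal K_1$. A limit $u$ along a sequence $\varepsilon\to0$ is psh and nonpositive, and satisfies both required inequalities. Moreover,
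$$\int f\,dd^cu\wedge\omega^{n-1}\ge\int f^2\omega^n>0.$$
Thus $u$ is nonconstant, and $u<0$ everywhere by the maximum principle. ∎

## 5. Smoothing, and the proof of Theorem A

### Proof of Theorem 2.1

Let $u$ be given by Proposition 4.1 and put $w=-u>0$. Let $r>0$ be small and put $N=|\log r|$. In Steps 1–3, constants denoted by $C$ are independent of $r$, of the point and of the chart.

Fix a smooth nonnegative radial mollifier supported in the unit ball. Let $w_i$ be the convolution of $w$ with this mollifier at scale $r$ in the chart $z_i$. It is smooth and positive on $U_i(3)$. Since $w$ is superharmonic in the chart, $w_i\le w$. Put
$$\psi_i=-\log w_i .$$

**Step 1: positivity.** The coefficients of $\theta$ are uniformly Lipschitz. Convolving the inequality $-dd^cw\ge cw\theta$ therefore gives $-dd^cw_i\ge w_i(c\theta-Cr\omega)$. Hence
$$dd^c\psi_i=-\frac{dd^cw_i}{w_i}+d\psi_i\wedge d^c\psi_i\ge c\theta-Cr\omega.\tag{5.1}$$

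**Step 2: comparison of charts.** For $x\in U_i(3)$ and $0<s\le1$, let $B_i(x,s)$ be the closed Euclidean ball in the chart $z_i$, and put
$$\mu_i(x,s)=\min_{B_i(x,s)}w\in(0,\infty).$$
Since $u$ is psh, $\mu_i(x,s)$ is a nonincreasing concave function of $\log s$. It is positive at $s=1$. Consequently, for $1\le L\le1/r$,
$$\Big(1-\frac{\log L}N\Big)\mu_i(x,r)\le\mu_i(x,Lr)\le\mu_i(x,r).\tag{5.2}$$

Choose $y\in B_i(x,r)$ with $w(y)=\mu_i(x,r)$. Then
$$B_i(x,r)\subset B_i(y,2r)\subset B_i(x,3r).$$
The function $w-\mu_i(x,3r)$ is superharmonic, and is nonnegative on the largest ball. The mean value inequality on $B_i(y,2r)$ gives
$$w_i(x)-\mu_i(x,3r)\le C\big(\mu_i(x,r)-\mu_i(x,3r)\big).$$
Together with (5.2), this yields
$$\mu_i(x,r)\le w_i(x)\le(1+C/N)\,\mu_i(x,r).\tag{5.3}$$

Similarly, the average of $w$ over $B_i(x,r)$ is at most $2^{2n}w(y)\le2^{2n}w_i(x)$. Differentiating the mollifier gives $|\nabla^kw_i|\le C_kr^{-k}w_i$. So, for fixed $r$, the first and second derivatives of the $\psi_i$ are uniformly bounded.

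There is a uniform $L\ge1$ such that $B_i(x,r)\subset B_j(x,Lr)$ whenever $x\in U_i(3)\cap U_j(3)$ and $r$ is small. Thus
$$\mu_i(x,r)\ge\mu_j(x,Lr)\ge(1-C/N)\,\mu_j(x,r).$$
By symmetry and (5.3),
$$|\psi_i-\psi_j|\le C/N\qquad\text{on }U_i(3)\cap U_j(3).\tag{5.4}$$

**Step 3: gluing.** Define smooth functions on $M$ by
$$S=\sum_i\zeta_i^2e^{N\psi_i},\qquad \psi=\frac1N\log S.$$
Fix $x$, and choose $j$ with $\zeta_j(x)=1$. By (5.4), $e^{N\psi_i(x)}\le CS(x)$ whenever $x\in U_i(3)$.

If $\zeta_i(x)=0$, then $d\zeta_i(x)=0$ because $\zeta_i\ge0$. The corresponding term of $S$ then has zero 2-jet at $x$. For the other indices put $p_i=\zeta_i^2e^{N\psi_i}/S$, so that $\sum p_i(x)=1$. Convexity of $(t_i)\mapsto\log\sum e^{t_i}$ gives, at $x$,
$$dd^c\log S\ge\sum_ip_i\,dd^c(N\psi_i+2\log\zeta_i).$$
Also,
$$p_i\,dd^c\log\zeta_i=\frac{e^{N\psi_i}}S\big(\zeta_i\,dd^c\zeta_i-d\zeta_i\wedge d^c\zeta_i\big)\ge-C\omega .$$
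The number of terms is bounded, so (5.1) gives
$$dd^c\psi\ge c\theta-C\,(r+1/N)\,\omega .$$

Now fix $r$ so small that $dd^c\psi\ge c(\theta-\frac\eta2\omega)$. Near $x$ we have
$$\psi=\psi_j+\frac1N\log\sum_i\zeta_i^2e^{N(\psi_i-\psi_j)}.$$
By Step 2, $d\psi$ and $dd^c\psi$ are therefore bounded on $M$.

**Step 4: properness.** With $x$ and $j$ as above, $e^{-\psi(x)}\le w_j(x)\le w(x)$. Let $\Lambda=\sup|d\psi|$. By (H2), for every $x\in M$,
$$v_0\,e^{-(n+1)(\psi(x)+\Lambda R)}\le\int_{B(x,R)}e^{-(n+1)\psi}\theta^n\le\int_Mw^{n+1}\theta^n\le B_0 .$$
So $\psi$ is bounded below. By (2.1), the function $\varphi=\psi/c+s\rho$ has all the required properties when $s>0$ is small. ∎

### Proof of Theorem A

If (2) holds, take $\alpha=d^c\varphi$.

If (1) holds, then $\theta=\omega$ satisfies (H1), and (H2) follows from bounded geometry. Apply Theorem 2.1 with $\eta=\frac12$ and double the resulting function. This gives (2).

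The function $\varphi$ in (2) is a strictly psh exhaustion, so $M$ is Stein by Grauert's theorem. Add a constant so that $\varphi\ge0$. Since $d\varphi$ is bounded, for small $s>0$ we have
$$dd^c(-e^{-s\varphi})=se^{-s\varphi}\big(dd^c\varphi-s\,d\varphi\wedge d^c\varphi\big)>0.$$
The map $-e^{-s\varphi}:M\to[-1,0)$ is proper. ∎

### Proof of Corollary B

Case 1 is immediate from Theorem A. In case 2, $X$ is Kähler hyperbolic [Gr]; this is also the case $W=\emptyset$ of Lemma 7.2 below.

In case 3, view the deformation as a family of complex structures $J_t$ on one compact manifold. Let $\omega_0$ be a Kähler form for $J_0$ whose lift is $d\alpha$, with $\alpha$ bounded. For small $t$, the $(1,1)$-part of $\omega_0$ with respect to $J_t$ is positive. It therefore dominates some Kähler form for $J_t$, and Theorem A applies. ∎

## 6. Proof of Theorem C

The condition is necessary: restrict a strictly psh exhaustion of $M$. For sufficiency we use Sarem's gluing [Sa, §6.1], with Theorem 2.1 in place of the Albanese map.

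Put $Z=\operatorname{Null}(\theta)$ and fix a Kähler form $\omega$ on $X$. We use the same letters for objects on $X$ and their lifts.

The class of $\theta$ is nef with positive volume. It therefore contains a Kähler current with analytic singularities whose singular set is exactly $Z$. This combines Demailly–Păun [DP, Theorem 0.5], Boucksom [Bo, Theorem 3.17] and Collins–Tosatti [CT, Theorem 1.1]. Explicitly, $Z$ is a proper analytic subset, and there are $\eta>0$ and a function $\sigma$, smooth on $X\setminus Z$ and tending to $-\infty$ along $Z$, with
$$\theta+dd^c\sigma\ge2\eta\omega .$$

Hypothesis (H1) holds on $M$ by assumption. Hypothesis (H2) holds because every ball of radius greater than $\operatorname{diam}X$ maps onto $X$. Let $\varphi$ be given by Theorem 2.1 for this $\eta$, and put $\Phi=\varphi+\sigma$. Then
$$dd^c\Phi\ge\eta\omega\qquad\text{on }M\setminus\pi^{-1}(Z),$$
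and $\Phi$ tends to $-\infty$ along $\pi^{-1}(Z)$.

Let $\tau$ be the given function on $\pi^{-1}(V)$. Choose $\xi\in C_c^\infty(V)$ equal to $1$ on an open neighbourhood $U$ of $Z$, and extend $\xi\tau$ by zero to $M$. On the closed set $F=M\setminus\pi^{-1}(U)$, the function $\sigma$ is bounded. Hence $\Phi|_F$ is proper and bounded below. After adding a constant, $\Phi\ge1$ on $F$.

Since each set $F\cap\{\Phi\le t\}$ is compact, there is a nondecreasing function $Q\ge0$ with
$$\xi\tau\ge-Q(t),\qquad dd^c(\xi\tau)\ge-Q(t)\,\omega\qquad\text{on }F\cap\{\Phi\le t\}.$$
Choose a smooth convex nondecreasing function $\chi$, vanishing on $(-\infty,0]$, such that
$$\eta\chi'(t)>Q(t),\qquad\chi(t)\ge t+Q(t)\qquad(t\ge1).$$
The function $\chi\circ\Phi$ vanishes near $\pi^{-1}(Z)$, so it is smooth and psh on $M$. Put
$$\Psi=\xi\tau+\chi\circ\Phi .$$

On $\pi^{-1}(U)$, the function $\Psi$ is strictly psh and $\Psi\ge\tau$. On $F$, we have $dd^c\Psi\ge(\eta\chi'(\Phi)-Q(\Phi))\,\omega>0$ and $\Psi\ge\Phi$. So $\Psi$ is a strictly psh exhaustion, and $M$ is Stein. ∎

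## 7. Relatively hyperbolic fundamental groups

**Theorem 7.1.** *Let $X$ be a connected compact Kähler manifold. Let $W\subsetneq X$ be the union of disjoint compact connected smoothly bounded domains $W_1,\dots,W_k$, with $k\ge0$. Assume:*

* *(a) The groups $H_i=\pi_1(W_i)$ inject into $\pi_1(X)$, and $\pi_1(X)$ is hyperbolic relative to them.*
* *(b) There is a smooth closed semipositive $(1,1)$-form $\theta$ on $X$ that is positive on $X\setminus\operatorname{int}W$, is $dd^c$-exact near $W$, and has zero periods on $\pi_2(X)$.*
* *(c) Some open neighbourhood of $W$ has Stein preimage in $\widetilde X$.*

*Then $\widetilde X$ is Stein.*

We use relative hyperbolicity in Osin's form [Os1]. Let $F$ be a finitely generated free group, and let $F*H_1*\dots*H_k\to\pi_1(X)$ be a surjection extending the inclusions. Measure word length using the free generators and all elements of the $H_i$. Then the kernel has a finite subset $\mathcal R$ such that each element of the kernel of length at most $L$ is a product of at most $CL$ conjugates of elements of $\mathcal R^{\pm1}$.

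Tildes on subsets of $X$ denote their full preimages in $\widetilde X$.

**Lemma 7.2.** *Assume (a). Let $\theta_0$ be a closed real 2-form on $X$ that vanishes near $W$ and has zero periods on $\pi_2(X)$. Then its lift to $\widetilde X$ has a smooth bounded primitive $\alpha_0$ that vanishes at every point of $\widetilde W$.*

*Proof.* By the Hurewicz theorem, the lift is $d\beta$ for some smooth 1-form $\beta$. Take a smooth triangulation of $X$ with $W$ as a subcomplex. Make it so fine that the closed star of each vertex $v$ lies in a coordinate ball $O_v$, with $\theta_0=0$ on $O_v$ if $v\in W$. Lift these data to $\widetilde X$.

For an edge path $p$, let $\ell(p)$ count its edges not contained in $\widetilde W$. We claim that, for some constant $C_1$,
$$\Big|\int_p\beta\Big|\le C_1\ell(p)\qquad\text{for every closed edge path }p.\tag{7.1}$$

Let $Y$ be the union of $W$ and the 1-skeleton. A spanning tree extending spanning trees of the $W_i$ identifies $\pi_1(Y)$ with a free product $F*H_1*\dots*H_k$. The kernel of $\pi_1(Y)\to\pi_1(X)$ is $\pi_1(\widetilde Y)$. Up to conjugacy, $p$ represents an element of this kernel of length at most $2\ell(p)+1$.

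The integral of $\beta$ over a loop is invariant under homotopy in $\widetilde Y$, because $d\beta=0$ on $\widetilde W$. It is also invariant under deck transformations $\gamma$, because $\gamma^*\beta-\beta$ is closed and hence exact. The integrals over conjugates of elements of $\mathcal R^{\pm1}$ are therefore uniformly bounded. This proves (7.1) when $\ell(p)\ge1$. If $\ell(p)=0$, then $p$ is constant or lies in a component of $\widetilde W$. That component is simply connected by (a), so the integral vanishes. The claim follows.

For a vertex $v$ of $\widetilde X$, define
$$G(v)=\inf_p\Big(\int_p\beta+C_1\ell(p)\Big),$$
where $p$ runs over the edge paths from a fixed vertex to $v$. This is finite by (7.1). For every edge $e$ from $v$ to $w$,
$$\Big|G(w)-G(v)-\int_e\beta\Big|\le C_1\ell(e).\tag{7.2}$$

On $X$, choose primitives $\beta_v$ of $\theta_0$ on the $O_v$, with $\beta_v=0$ for $v\in W$. Choose also a smooth partition of unity $(\xi_v)$ subordinate to the open stars. Lift both to $\widetilde X$. On each lifted ball define $G_v$ by $dG_v=\beta-\beta_v$ and $G_v(v)=G(v)$.

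Let $v,w$ be vertices of a simplex $\Delta$. We have $d(G_v-G_w)=\beta_w-\beta_v$. By (7.2), $G_v-G_w$ is uniformly bounded on $\Delta$, and it vanishes on $\Delta$ if $\Delta\subset\widetilde W$.

Put $\alpha_0=\beta-d\big(\sum_v\xi_vG_v\big)$. Let $x\in\widetilde X$, let $\Delta$ be the smallest simplex containing $x$, and let $w$ be a vertex of $\Delta$. At $x$,
$$\alpha_0=\sum_{v\in\Delta}\xi_v\beta_v-\sum_{v\in\Delta}(G_v-G_w)\,d\xi_v .$$
This is uniformly bounded, and it vanishes if $x\in\widetilde W$. ∎

### Proof of Theorem 7.1

By (b), there is $f\in C^\infty(X)$ such that $\theta_0=\theta-dd^cf$ vanishes near $W$. Let $\alpha_0$ be given by Lemma 7.2. For small $s>0$ put
$$\theta'=\theta+s\,dd^ce^f,\qquad\alpha=\alpha_0+d^c(f+se^f).$$
Then $d\alpha$ is the lift of $\theta'$, and $\alpha$ is bounded.

If $s$ is small enough, $\theta'$ is positive on the compact set $X\setminus\operatorname{int}W$. Over $W$,
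$$\theta'=(1+se^f)\theta+se^f\,df\wedge d^cf,\qquad i\alpha^{1,0}\wedge\alpha^{0,1}=\tfrac14(1+se^f)^2\,df\wedge d^cf .$$
Thus $\theta'$ is semipositive, has positive volume, and satisfies $i\alpha^{1,0}\wedge\alpha^{0,1}\le A\theta'$ on $\widetilde X$ for some $A$.

Since $\theta'$ is positive outside $W$, we have $\operatorname{Null}(\theta')\subset W$. By (c), the preimage of a neighbourhood of $W$ has a strictly psh exhaustion. Theorem C now applies. ∎

### Proof of Corollary D

After passing to a finite-index subgroup, we may assume that $\Gamma_0$ is torsion-free with unipotent parabolic subgroups. By Hummel–Schroeder [HS], we may also assume that $X_\Gamma$ is Kähler and has a Riemannian metric of nonpositive curvature for every finite-index $\Gamma<\Gamma_0$. In particular $\pi_2(X_\Gamma)=0$. We choose $\Gamma'$ and check the hypotheses of Theorem 7.1 for $X_{\Gamma'}$.

**Condition (a).** The group $\Gamma_0$ is hyperbolic relative to representatives $P_1,\dots,P_m$ of its cusp subgroups [Fa]. The Dehn filling theorem [Os2, Theorem 1.1] gives a finite set $\mathcal F\subset\Gamma_0\setminus\{1\}$ with the following property. If the subgroups $N_j\lhd P_j$ avoid $\mathcal F$ and $N$ is their normal closure, then the $P_j/N_j$ inject into $\Gamma_0/N$, which is hyperbolic relative to them.

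By residual finiteness, choose a finite-index normal subgroup $\Gamma'\lhd\Gamma_0$ avoiding $\mathcal F$. Let $N_j$ be the intersection of $\Gamma'$ with the centre of $P_j$. Then $N$ is generated by the centres of all the cusp subgroups of $\Gamma'$. These centres are generated by the meridians of the boundary tori, so van Kampen's theorem gives
$$\pi_1(X_{\Gamma'})=\Gamma'/N.$$
This group has finite index in $\Gamma_0/N$. It is therefore hyperbolic relative to its intersections with the conjugates of the $P_j/N_j$, one for each cusp of $\Gamma'$. These are the fundamental groups of the boundary tori, and they inject. So (a) holds for closed tubular neighbourhoods of the tori.

**Conditions (b) and (c).** We use the coordinates of [Sa, §2]. The boundary tori have disjoint disc-bundle neighbourhoods $V_i$ whose universal covers are
$$\big\{(b,v)\in\mathbb C\times\mathbb C^{n-1}:\ t(b,v)<t_i\big\},\qquad t=\log|b|^2+\frac{2\pi}{l_i}|v|^2,$$
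for constants $l_i>0$ and $t_i<0$. The function $t$ descends to $V_i$, and the torus is $\{t=-\infty\}$. Off the torus, the suitably normalised complex hyperbolic form is $dd^cp$, where $p=-\log(-t)$.

Take $W_i=\{t\le t_i-1\}$. On $V_i$, replace $dd^cp$ by $dd^c(\chi_i\circ p)$, where $\chi_i$ is smooth, convex, nondecreasing, constant near $-\infty$, and equal to the identity for the values of $p$ with $t\ge t_i-2$. This gives a form $\theta$ on $X_{\Gamma'}$ satisfying (b).

By (a), the components of the preimage of $V_i$ are copies of the displayed domain. That domain is pseudoconvex because $t$ is psh on $\mathbb C^n$. This proves (c), so $\widetilde{X_{\Gamma'}}$ is Stein.

**Finite-index subgroups.** Let $\Gamma<\Gamma'$ have finite index. The covering of ball quotients extends to a finite holomorphic map $X_\Gamma\to X_{\Gamma'}$, given near each torus by $(b,v)\mapsto(b^d,v)$. The fibre product $X_\Gamma\times_{X_{\Gamma'}}\widetilde{X_{\Gamma'}}$ is a covering of $X_\Gamma$. It is finite over a Stein manifold, hence Stein. Finally, $\widetilde{X_\Gamma}$ covers each of its components, and a covering of a Stein manifold is Stein. ∎
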